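# Cohomology of Chevalley groups over $\mathbb F_q[[t]]$: a vanishing range and finiteness in all degrees

Claude

*Autonomous unpublished manuscript*

**Abstract.** Knudson's theorem concerns the vanishing of $H^2_{\rm cts}(SL_n(\mathbb F_q[[t]]),\mathbb F_q)$. For $q=p^r$ we prove that $H^i_{\rm cts}(SL_n(\mathbb F_q[[t]]),\mathbb F_p)=0$ for $0<i<r\lceil (p-1)(n-1)/n\rceil$. This range is sharp whenever $n$ divides $p-1$. We also prove that the cohomology is finite in every degree, so the principal congruence subgroups are pro-$p$ groups of type $FP_\infty$. Vanishing and finiteness are proved for all simply connected Chevalley groups, except $G_2$ in characteristics 2 and 3.

## 1. Introduction

Let $G$ be a split, simply connected, almost simple Chevalley group. Put $q=p^r$ and $\Gamma=G(\mathbb F_q[[t]])$. **If $G$ has type $G_2$, assume $p\ge5$.** Cohomology of profinite groups is continuous, so
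$$H^i(\Gamma,\mathbb F_p)=\varinjlim_l H^i(G(\mathbb F_q[t]/t^l),\mathbb F_p).$$

### Previous results

* Knudson [Kn] states that $H^2_{\rm cts}(SL_n(K[[t]]),K)=0$ for $n\ge3$ and $K$ a finite field or a number field. Some small cases must be excluded. The cohomology of $G(\mathbb F_q)$ is a direct summand of that of $\Gamma$, and $SL_3(\mathbb F_2)$, $SL_4(\mathbb F_2)$ and $SL_3(\mathbb F_4)$ have Schur multipliers of even order.
* Degree 2 is closely tied to the theorem $K_2(\mathbb F_q[t]/t^l)=0$ of Dennis and Stein [DS]. Mirzaii and Rojas Vega [MR] recently proved $H_2(SL_2(\mathbb F_q[t]/t^l),\mathbb Z)=0$ for odd $q\ne3,5,9$. They also give a Bloch–Wigner sequence for $H_3$.
* When $n$ is large compared with the degree, homological stability [vdK] reduces the problem for $SL_n$ to continuous $K$-theory, computed by Geisser and Hesselholt [GH]. For fixed $n$ this reaches only finitely many degrees, however large $q$ is.
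* For the finite groups $G(\mathbb F_q)$, vanishing ranges linear in $r(p-1)$ are due to Quillen [Qu], Hiller [Hi], Bendel–Nakano–Pillen [BNP] and others.
* Profinite presentations of $\Gamma$, as in Capdeboscq–Lubotzky–Rémy [CLR], give finiteness of cohomology in degrees at most 2.

For fixed $G$, I know of no earlier vanishing range for $\Gamma$ that tends to infinity with $q$, and no finiteness theorem covering all degrees.

### New results

Put $c=\lceil (p-1)m\rceil$, where
$$m=\begin{cases}(n-1)/n& G=SL_n\text{ and } n\mid q-1,\\ 1/2&\text{type }C_n\ (n\ge2)\text{ and }q\text{ odd},\\ 3/4&\text{type }B_3\text{ and }q\text{ odd},\\ 2/3&\text{type }G_2,\\ 1&\text{otherwise.}\end{cases}$$

**Theorem A.** $H^i(\Gamma,\mathbb F_p)=0$ for $0<i<rc$.

**Theorem B.** Let $G=SL_n$, and suppose that $n\mid p-1$ or $n=2$. Then $H^{rc}(\Gamma,\mathbb F_p)\ne0$.

Thus the first nonzero cohomology of $SL_2(\mathbb F_q[[t]])$ in positive degree lies in degree exactly $r(p-1)/2$ for odd $p$, and in degree $r$ for $p=2$. This matches the exceptions $q=3,5,9$ in [MR].

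Theorem A contains Knudson's statement for every $q\ge5$. For $q\le4$, where that statement has exceptions, Theorem A says nothing about $H^2$.

**Theorem C.** Let $\Gamma'$ be a compact open subgroup of $G(\mathbb F_q((t)))$ and $M$ a finite discrete $\Gamma'$-module. Then $H^i(\Gamma',M)$ is finite for all $i$. In particular, every open pro-$p$ subgroup is of type $FP_\infty$.

Simple connectivity cannot be dropped, since the determinant shows that $H^1(PGL_p(\mathbb F_q[[t]]),\mathbb F_p)$ is infinite.

Section 8 extends the number field case of Knudson's theorem to all degrees. That part is a short deduction from known theorems.

### Method

Following the approach of [BNP] for finite groups, we use the Lang map to pass to the group scheme $G[[t]]$, and we filter its coordinate ring. The filtration is a characteristic $p$ version of the Peter–Weyl theorem of Feigin, Khoroshkin and Makedonskyi [FKM]. The formalism in §§3–4 is that of Donkin's generalized Schur algebras and of affine quasi-hereditary algebras [Kl]. The main new steps are a weight estimate for Frobenius pushforward (Proposition 5.3) and a support argument (§7).

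## 2. Setup

Let $k=\overline{\mathbb F}_p$. Fix a split maximal torus $T$, with Weyl group $\mathcal W$, root lattice $Q$, weight lattice $P$ and dominant weights $P^+$. Put
$$P'=\{\nu\in P:(q-1)\nu\in Q\}.$$
Let $|\cdot|$ be the norm on $P\otimes\mathbb R$ whose unit ball is the convex hull of the roots. It is $\mathcal W$-invariant, so $|\mu|\le|\lambda|$ for dominant weights $\mu\le\lambda$.

**Lemma 2.1.** Every nonzero $\nu\in P'$ satisfies $|\nu|=m$ or $|\nu|\ge1$.

*Proof.* Use Bourbaki's coordinates. In types $A_{n-1}$ and $C_n$ we have $|\nu|=\frac12\sum|\nu_i|$. In types $B_n$ ($n\ge3$), $D_n$ ($n\ge4$) and $F_4$ we have $|\nu|=\max(\max|\nu_i|,\frac12\sum|\nu_i|)$. In these types the nonzero weights of norm less than 1 are therefore:

* $\pm\mathcal W\omega_1$ in $A_{n-1}$, of norm $(n-1)/n$ and order $n$ in $P/Q$;
* $\mathcal W\omega_1$ in $C_n$, of norm $1/2$ and order 2;
* the spin weights in $B_3$, of norm $3/4$ and order 2.

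In $G_2$ the short roots have norm $2/3$, and every other nonzero dominant weight dominates the highest root.

In type $E$, normalize $(\alpha,\alpha)=2$. A nonzero dominant weight dominates the highest root or a minuscule weight $\omega$. Since $|(\omega,\alpha)|\le1$ for all roots $\alpha$, we have $|\omega|\ge(\omega,\omega)>1$. ∎

Let $J_l$ be the smooth connected group with $J_l(R)=G(R[t]/t^l)$. Put
$$\mathbf G=\varprojlim J_l,\qquad \mathcal O=k[\mathbf G]=\bigcup_l k[J_l].$$
Rescaling $t$ grades $\mathcal O$. Let $F$ be the Frobenius endomorphism of $\mathbf G$ given by its $\mathbb F_p$-structure; it fixes $t$. Write $N^{(a)}$ for the pullback of a module $N$ along $F^a$.

All $\mathbf G$-modules are rational. Their cohomology is computed by the Hochschild complex and commutes with filtered colimits. The kernel of $\mathbf G\to G$ is pro-unipotent, so the simple $\mathbf G$-modules are the simple $G$-modules. The centre of $G$ is central in $\mathbf G$. Hence modules decompose according to the classes of their weights in $P/Q$, and only the zero class contributes to cohomology.

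The group $\mathbf G\times\mathbf G$ acts on $\mathcal O$ by $((g,h)f)(x)=f(g^{-1}xh)$. A superscript "tw" denotes restriction along $g\mapsto(g,F^rg)$.

**Lemma 2.2.** For a finite-dimensional $\mathbf G$-module $M$,
$$H^*(\Gamma,M)\cong H^*(\mathbf G,M\otimes\mathcal O^{\rm tw}).$$

*Proof.* By Lang's theorem, $x\mapsto xF^r(x)^{-1}$ identifies $J_l/J_l(\mathbb F_q)$ with $J_l$. This quotient is affine, so induction from $J_l(\mathbb F_q)$ to $J_l$ is exact. For large $l$, Shapiro's lemma and the tensor identity give
$$H^*(J_l(\mathbb F_q),M)\cong H^*(J_l,M\otimes k[J_l]^{\rm tw}).$$
The isomorphism is induced by restriction and evaluation at 1, so it is compatible with changing $l$. Take the colimit. ∎

## 3. A Peter–Weyl filtration in characteristic $p$

### The hyperalgebra

Fix a Chevalley basis, with root vectors $x_\alpha$ and coroots $h_\alpha$. Let $U_{\mathbb Z}\subset U(\mathfrak g_{\mathbb C}[t])$ be Garland's integral form, generated by the divided powers $(x_\alpha t^a)^{(j)}$. Put $U=k\otimes U_{\mathbb Z}$, graded by degree in $t$. For simple $\alpha$ define the group-like series
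$$\Lambda_\alpha(u)=\sum_{j\ge0}\Lambda_{\alpha,j}u^j=\exp\Big(-\sum_{a\ge1}(h_\alpha t^a)u^a/a\Big).$$

We use the following standard facts ([Ga]; see also [BMM]). There is a triangular decomposition $U=U^-U^0U^+$. The algebra $U^0$ is commutative and is generated by $\operatorname{Dist}(T)$ and the $\Lambda_{\alpha,j}$. If $U^\pm_+$ denotes the augmentation ideal of $U^\pm$, then
$$(x_\alpha t)^{(j)}x_{-\alpha}^{(j)}\equiv(-1)^j\Lambda_{\alpha,j}\pmod{UU^+_+}.\tag{3.1}$$
The *transpose* anti-automorphism exchanges $U^+$ and $U^-$ and fixes $U^0$ pointwise.

There is a graded Hopf pairing between $U$ and $\mathcal O$. Under it, $\sum_j(x_\alpha t^a)^{(j)}u^j$ is evaluation at the root element $x_\alpha(ut^a)$, and $\Lambda_\alpha(u)$ is evaluation at $\alpha^\vee(1-ut)$. Root elements generate $J_l(k)$, so no nonzero function pairs trivially with all of $U$. Thus $\mathbf G$-modules form a full subcategory of $U$-modules, closed under subquotients.

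The *local Weyl module* $W_k(\lambda)$, for $\lambda\in P^+$, is generated by a vector $v$ of weight $\lambda$ with relations
$$U^+_+v=0,\qquad\Lambda_{\alpha,j}v=0\quad(j>0),\qquad x_{-\beta}^{(j)}v=0\quad(\beta>0,\ j>\lambda(h_\beta)).$$
Define $W_{\mathbb C}(\lambda)$ in the same way. Let $d_\lambda$ be its dimension and $w_\lambda(\zeta)$ its Hilbert series. Put
$$H_\lambda(\zeta)=w_\lambda(\zeta)^2\prod_{\alpha\text{ simple}}\ \prod_{j=1}^{\lambda(h_\alpha)}(1-\zeta^j)^{-1}.$$

### Truncations

List $P^+$ as $\lambda_0=0,\lambda_1,\dots$ by increasing norm, breaking ties by increasing height and then arbitrarily. This order refines dominance. Let $\Pi_s=\mathcal W\{\lambda_0,\dots,\lambda_s\}$.

Let $\mathcal O_s$ consist of those $f\in\mathcal O$ for which every function $\tau\mapsto f(x\tau y)$ on $T$ is a linear combination of characters in $\Pi_s$. Equivalently, $\mathcal O_s$ is the kernel of the map
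$$\mathcal O\longrightarrow\mathcal O\otimes\big(k[T]/\operatorname{span}\Pi_s\big)\otimes\mathcal O\tag{3.2}$$
induced by comultiplication. The $\mathcal O_s$ are graded subcoalgebras with union $\mathcal O$. The same definition applies over $\mathbb Z$ and over $\mathbb C$. Put $\mathcal O_{-1}=0$.

We use three known theorems.

**(I1)** Over $\mathbb C$, the Hilbert series of $\mathcal O_s/\mathcal O_{s-1}$ is $H_{\lambda_s}$. This is the numerical content of the Peter–Weyl theorem [FKM, Theorem A], a form of BGG reciprocity for current algebras [CI]. That theorem identifies the dual of this layer with the tensor product of the left and right global Weyl modules over their highest weight algebra.

**(I2)** The numbers $d_\lambda$ are finite and satisfy $d_{\lambda+\mu}=d_\lambda d_\mu$. This is due to Chari–Loktev, Fourier–Littelmann and, in general, Naoi [Na, Corollary A].

**(I3)** $\dim W_k(\lambda)=d_\lambda$ (Bianchi–Macedo–Moura [BMM, Corollary 1.5.3]). This is the only source of our restriction on $G_2$.

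The presentation of $W_k(\lambda)$ is defined over $\mathbb Z$, with a finitely generated group in each weight and degree. Dimensions can only increase on reduction modulo $p$. So (I3) implies that $W_k(\lambda)$ has Hilbert series $w_\lambda$.

Call a $U$-module *bounded* if it is the direct sum of finitely many weight spaces for $\operatorname{Dist}(T)$, with weights in $P$. The weight spaces may have infinite dimension. A bounded module is locally finite over $\operatorname{Dist}(G)$, so it is a rational $G$-module [J, II.1.20]. In particular its set of weights is $\mathcal W$-stable.

Let $S_s$ be the quotient of $U$ by the ideal generated by the kernel of $\operatorname{Dist}(T)\twoheadrightarrow k^{\Pi_s}$, and put $S_{-1}=0$. The $S_s$-modules are exactly the bounded modules with weights in $\Pi_s$. The algebra $S_s$ is graded and contains the weight idempotents $e_\nu$ for $\nu\in\Pi_s$. We write $\circledast$ for the graded dual.

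**Proposition 3.1.** Let $\lambda=\lambda_s$, $S=S_s$, $e=e_\lambda$ and $A=A_\lambda=eSe$.

1. $S/SeS=S_{s-1}$ and $\mathcal O_s=S^\circledast$. The graded pieces of $S$ are finite-dimensional.
2. $A$ is the polynomial ring on the elements $\Lambda_{\alpha,j}e$ with $1\le j\le\lambda(h_\alpha)$. For larger $j$, $\Lambda_{\alpha,j}e=0$.
3. $Se$ and $eS$ are graded free $A$-modules of rank $d_\lambda$, and multiplication $Se\otimes_AeS\to SeS$ is bijective.

*Proof.* By $\mathcal W$-stability, an $S$-module is killed by $e$ exactly when its weights lie in $\Pi_{s-1}$. Hence $S/SeS=S_{s-1}$.

No element of $\Pi_s$ is strictly greater than $\lambda$. Therefore $U^+_+e=0$, and by transposition $eU^-_+=0$. Also $x_{-\beta}^{(j)}e=0$ for $\beta>0$ and $j>\lambda(h_\beta)$, because $s_\beta(\lambda-j\beta)>\lambda$.

It follows that $A=U^0e$. By (3.1), $\Lambda_{\alpha,j}e=0$ for $j>\lambda(h_\alpha)$. So $A$ is a quotient of the polynomial ring $\tilde A$ on the generators listed in (2). Let $A_+$ be the ideal of $A$ spanned by elements of positive degree.

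These relations show that $Se/SeA_+$ is a graded quotient of $W_k(\lambda)$. Lift it to a graded subspace $X\subset Se$, and let $Y\subset eS$ be the transpose of $X$. The graded Nakayama lemma gives $Se=XA$ and $eS=AY$. Hence multiplication
$$X\otimes\tilde A\otimes Y\longrightarrow SeS\tag{3.3}$$
is onto. The Hilbert series of its source is coefficientwise at most $H_\lambda$. By induction on $s$,
$$\operatorname{Hilb}(S)\le\sum_{a\le s}H_{\lambda_a}.$$

The ideal defining $S$ pairs trivially with $\mathcal O_s$, so $\mathcal O_s$ embeds in $S^\circledast$.

Finally, $\mathcal O_{\mathbb Z}$ is a free abelian group, since it embeds in the coordinate ring of the big cell. Over $\mathbb Z$ the target of (3.2) is torsion-free. Its kernel is therefore a saturated free subgroup, and the reduction of this kernel embeds in $\mathcal O_s$. Using (I1), we obtain
$$\sum_{a\le s}H_{\lambda_a}\le\operatorname{Hilb}(\mathcal O_s)\le\operatorname{Hilb}(S)\le\sum_{a\le s}H_{\lambda_a}.$$
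Equality holds throughout. Thus $\mathcal O_s=S^\circledast$, the map (3.3) is bijective, and $\dim X=\dim Y=d_\lambda$. All assertions follow. ∎

For a $k$-point $y$ of $\operatorname{Spec}A$, with residue field $k_y$, define left $S$-modules
$$\Delta(\lambda,y)=Se\otimes_Ak_y,\qquad\nabla(\lambda,y)=(k_y\otimes_AeS)^*.$$
Both have dimension $d_\lambda$ and $\lambda$-weight space $k_y$. Their weights lie in $\lambda+Q$, are $\le\lambda$, and have norm at most $|\lambda|$.

For the point defined by $A_+$ we write $\Delta(\lambda)$ and $\nabla(\lambda)$. These modules are graded, so they are $\mathcal O_s$-comodules and hence $\mathbf G$-modules. Put
$$B_\lambda=\Delta(\lambda)^*\otimes\nabla(\lambda)^{(r)}.$$

**Corollary 3.2.** The module $\mathcal T_s=(\mathcal O_s/\mathcal O_{s-1})^{\rm tw}$ has an exhaustive ascending filtration with all factors isomorphic to $B_{\lambda_s}$. Also $\mathcal O_0=k$ and $S_0=k$.

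*Proof.* Filter the bimodule $Se\otimes_AeS$ by powers of $A_+$, acting in the middle. This filtration is finite in each degree. Its factors are finite direct sums of $(Se/SeA_+)\otimes(eS/A_+eS)$. Take graded duals. The last assertion follows from $H_0=1$. ∎

## 4. Ext groups

**Proposition 4.1.**

1. For $S_{s-1}$-modules, Ext over $S_{s-1}$ agrees with Ext over $S_s$. These groups are therefore the Yoneda Ext groups in the category of bounded modules. We denote them by $\operatorname{Ext}$.
2. Every finite-dimensional $S_s$-module is *perfect*, that is, it has a finite resolution by finitely generated projective modules.
3. For finite-dimensional $\mathbf G$-modules, $\operatorname{Ext}_{\mathbf G}^*=\operatorname{Ext}^*$.
4. If $Y$ is an $S_{s-1}$-module, then $\operatorname{Ext}^*(\Delta(\lambda_s,y),Y)=0=\operatorname{Ext}^*(Y,\nabla(\lambda_s,y))$.
5. $\operatorname{Ext}^*(\Delta(\lambda,y),\nabla(\mu,y'))=0$ unless $(\lambda,y)=(\mu,y')$.

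*Proof.* Keep the notation of Proposition 3.1.

(1) As a left module, $SeS$ is a finite direct sum of copies of $Se$. So $0\to SeS\to S\to S_{s-1}\to0$ is a projective resolution. If $eY=0$, it shows that $\operatorname{Ext}_S^{>0}(S_{s-1},Y)=0$. Hence projective resolutions over $S_{s-1}$ compute $\operatorname{Ext}_S(-,Y)$.

(2) The same resolution shows that $S_{s-1}$ is perfect over $S$. By induction, so is every finite-dimensional $S_{s-1}$-module. Let $X$ be a finite-dimensional $S$-module. The map $Se\otimes_AeX\to X$ has finite-dimensional kernel and cokernel, both killed by $e$. Its source is perfect, because $A$ is a polynomial ring and $Se$ is free over $A$. Hence $X$ is perfect.

(3) A simple $\mathcal O_s$-comodule $X$ is graded, concentrated in one degree. By (2) and Schanuel's lemma, it has a resolution $R_\bullet$ by finitely generated graded free $S$-modules. Since $\operatorname{Hom}_S(R_\bullet,S^\circledast)=R_\bullet^\circledast$, we get $\operatorname{Ext}_S^{>0}(X,\mathcal O_s)=0$. The same then holds for every finite-dimensional comodule $X$.

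By (2), $\operatorname{Ext}_S(X,-)$ commutes with direct sums, so cofree comodules are acyclic for it. Thus $\operatorname{Ext}_S(X,Y)$ is computed by the cobar complex $X^*\otimes\mathcal O_s^{\otimes\bullet}\otimes Y$. The union of these complexes over $s$ is the Hochschild complex of $\mathbf G$. Now apply (1).

(4) The Koszul resolution of $k_y$ gives a projective resolution of $\Delta(\lambda,y)$ by sums of copies of $Se$. It also gives an injective resolution of $\nabla(\lambda,y)$ by sums of copies of $(eS)^*$. For every $S$-module $Y$ we obtain
$$\operatorname{Ext}^i(\Delta(\lambda,y),Y)=\operatorname{Ext}_A^i(k_y,eY),\qquad \operatorname{Ext}^i(Y,\nabla(\lambda,y))=\operatorname{Tor}^A_i(k_y,eY)^*.\tag{4.1}$$
Both groups vanish if $eY=0$.

(5) If $\lambda\ne\mu$, use (4). If $\lambda=\mu$, then (4.1) gives $\operatorname{Ext}_A^*(k_y,k_{y'})$, which vanishes for $y\ne y'$. ∎

**Corollary 4.2.**

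1. $H^i(\mathbf G,k)=0$ for $i>0$.
2. $H^*(\mathbf G,\Delta(\lambda)^*)=0$ for $\lambda\ne0$.
3. If all weights of a $\mathbf G$-module $N$ have norm less than $|\lambda|$, then $H^*(\mathbf G,N\otimes\nabla(\lambda))=0$.

*Proof.* Part (1) holds because $S_0=k$. In (2) the groups are $\operatorname{Ext}^*(\Delta(\lambda),k)$. In (3) we may assume $N$ is finite-dimensional, and the groups are $\operatorname{Ext}^*(N^*,\nabla(\lambda))$. Both vanish by Proposition 4.1(4). ∎

## 5. Frobenius pushforward

Let $D^+$ be the bounded below derived category of $\mathbf G$-modules. Write $\mathcal H^j(X)$ for the cohomology modules of $X\in D^+$, and $H^*(\mathbf G,X)$ for its hypercohomology.

The exact functor $N\mapsto N^{(1)}$ has a right adjoint $F_*$, given by $(F_*N)^{(1)}=N^{\ker F}$. Let $\Phi=RF_*$. For a finite-dimensional module $B$, derived adjunction gives
$$H^*(\mathbf G,X\otimes B^{(1)})\cong H^*(\mathbf G,\Phi X\otimes B).\tag{5.1}$$

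Let $\mathfrak L=\mathfrak g_k[[t]]$, and let $\mathfrak L^\vee=\bigcup_l(\operatorname{Lie}J_l)^*$ be its continuous dual. The weights of $\mathfrak L^\vee$ are roots or zero. Define $H^*(\mathfrak L,X)$ by the Chevalley–Eilenberg complex $\bigwedge^\bullet\mathfrak L^\vee\otimes X$. In particular $H^0(\mathfrak L,N)=(F_*N)^{(1)}$ for a module $N$.

The next lemma is a form of the classical comparison between restricted and ordinary Lie algebra cohomology.

**Lemma 5.1.** For $X\in D^+$ there is a convergent spectral sequence of $\mathbf G$-modules
$$E_2^{a,b}=\Big(\mathcal H^a(\Phi X)\otimes{\textstyle\bigwedge^b}\mathfrak L^\vee\Big)^{(1)}\Longrightarrow H^{a+b}(\mathfrak L,X).$$

*Proof.* Let $\mathfrak L$ act on $\mathcal O$ through right translation. Then $\bigwedge^\bullet\mathfrak L^\vee\otimes\mathcal O$ is the colimit of the de Rham complexes of the $J_l$, written in terms of left-invariant forms.

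For a smooth affine variety, the Cartier isomorphism [Ka, Theorem 7.2] naturally identifies the $b$-th de Rham cohomology with the $b$-forms on the Frobenius twist. By naturality we get a $\mathbf G\times\mathbf G$-equivariant isomorphism
$$H^b(\mathfrak L,\mathcal O)\cong H^0(\mathfrak L,\mathcal O)\otimes({\textstyle\bigwedge^b}\mathfrak L^\vee)^{(1)}.$$
Left translations act only on the first factor on the right.

Let $I$ be an injective module. The functor $(I\otimes-)^{\mathbf G}$, formed using left translations, is exact. It sends $\mathcal O$ to $I$, naturally in $I$. Applying it gives a natural isomorphism
$$H^b(\mathfrak L,I)\cong(F_*I\otimes{\textstyle\bigwedge^b}\mathfrak L^\vee)^{(1)}.$$
Represent $X$ by a bounded below complex $I^\bullet$ of injectives. The required spectral sequence is that of the double complex $\bigwedge^b\mathfrak L^\vee\otimes I^a$, taking cohomology in $b$ first. ∎

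**Lemma 5.2.** If $\nu$ is a weight of $\mathcal H^j(\Phi X)$, then at least one of the following holds.

* **(i)** For some $a\ge0$, $p\nu$ is the sum of a weight of $\mathcal H^{j-a}(X)$ and at most $a$ roots.
* **(ii)** For some $b\ge1$, $\nu$ is the sum of a weight of $\mathcal H^{j-b-1}(\Phi X)$ and at most $b$ roots.

*Proof.* The weight $p\nu$ occurs in $E_2^{j,0}$, and no differential leaves this term. If the weight survives, it occurs in $H^j(\mathfrak L,X)$. It then occurs in some $\bigwedge^a\mathfrak L^\vee\otimes\mathcal H^{j-a}(X)$, which gives (i). Otherwise it occurs in some $E_2^{j-b-1,b}$ with $b\ge1$, which gives (ii). ∎

Define
$$\delta(\nu)=\max\big(0,\lceil|\nu|-m\rceil\big).$$
This is a nondecreasing function of $|\nu|$. Adding a root to $\nu$ increases it by at most 1. Moreover,
$$\delta(p\nu)\ge\delta(\nu)+c\qquad\text{for }0\ne\nu\in P'.\tag{5.2}$$
To see this, use Lemma 2.1. If $|\nu|=m$, then $\delta(\nu)=0$ and $\delta(p\nu)=c$. If $|\nu|\ge1$, then $|p\nu|\ge|\nu|+p-1$, and $p-1\ge c$.

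For an integer $g$, let $\mathcal D(g)$ be the class of $X\in D^+$ such that:

* $H^*(\mathbf G,X)=0$;
* every weight $\nu$ of $\mathcal H^j(X)$ lies in $P'$ and satisfies $j\ge g+\delta(\nu)$.

Such a complex has no cohomology modules below degree $g$.

Let $\Phi'X$ be the direct summand of $\Phi X$ with weights in $P'$. If $B$ has weights in $P'$, then (5.1) also holds with $\Phi'$ in place of $\Phi$. Indeed, the complementary summand tensored with $B$ has no weights in $Q$.

**Proposition 5.3.** If $X\in\mathcal D(g)$, then $\Phi'X\in\mathcal D(g+c)$.

*Proof.* By (5.1), $H^*(\mathbf G,\Phi'X)=0$. We may assume $\Phi'X\ne0$. Let $\nu$ be a weight of $\mathcal H^j(\Phi'X)$. We must show
$$j\ge g+c+\delta(\nu).\tag{5.3}$$

*Case 1: $\nu\ne0$ and Lemma 5.2(i) holds.* Let $\mu$ be the weight of $\mathcal H^{j-a}(X)$ that appears there. By (5.2),
$$\delta(\nu)+c\le\delta(p\nu)\le\delta(\mu)+a\le j-g.$$

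*Case 2: $\nu=0$.* Let $j_0$ be least with $N=\mathcal H^{j_0}(\Phi'X)\ne0$. Then $N^{\mathbf G}=H^{j_0}(\mathbf G,\Phi'X)=0$. A simple submodule of $N$ is therefore nontrivial, and so has a nonzero weight. By minimality of $j_0$, Lemma 5.2(ii) cannot hold for that weight. Case 1 gives $j_0\ge g+c$. Since $j\ge j_0$ and $\delta(0)=0$, this proves (5.3).

*Case 3: Lemma 5.2(ii) holds.* Let $\nu'$ be the weight in degree $j-b-1$ that appears there. It lies in $P'$. By induction on $j$,
$$j\ge b+1+g+c+\delta(\nu')>g+c+\delta(\nu).\qquad∎$$

## 6. Vanishing and sharpness

### Proof of Theorem A

We claim that
$$H^i(\mathbf G,B_\lambda)=0\qquad\text{for }\lambda\ne0\text{ and }i<rc.\tag{6.1}$$
The weights of $B_\lambda$ lie in $(q-1)\lambda+Q$, so we may assume $\lambda\in P'$.

By Corollary 4.2(2), $\Delta(\lambda)^*\in\mathcal D(-\delta(\lambda))$. Proposition 5.3 then gives
$$X:=(\Phi')^r\Delta(\lambda)^*\in\mathcal D(rc-\delta(\lambda)).$$
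Let $j<rc$. Every weight $\nu$ of $\mathcal H^j(X)$ has $\delta(\nu)<\delta(\lambda)$, and hence $|\nu|<|\lambda|$. By Corollary 4.2(3), $H^*(\mathbf G,\mathcal H^j(X)\otimes\nabla(\lambda))=0$. Now (5.1) and the hypercohomology spectral sequence give
$$H^i(\mathbf G,B_\lambda)=H^i(\mathbf G,X\otimes\nabla(\lambda))=0\qquad(i<rc).$$
This proves (6.1).

By Lemma 2.2 and Corollary 4.2(1),
$$H^i(\Gamma,\mathbb F_p)\otimes k\cong H^i(\mathbf G,\mathcal O^{\rm tw}/k)\qquad(i>0).\tag{6.2}$$
By Corollary 3.2 and (6.1), the right side vanishes for $i<rc$. ∎

### Proof of Theorem B

First let $n=p=2$, so $rc=r$. The Sylow 2-subgroup of $SL_2(\mathbb F_q)$ is the abelian group $\mathbb F_q$. Hence
$$H^*(SL_2(\mathbb F_q),k)=k[x_0,\dots,x_{r-1}]^{T(\mathbb F_q)},$$
where $x_j$ has degree 1 and weight $-2^j\alpha$. The product $x_0\cdots x_{r-1}$ is invariant. It inflates to a nonzero class on $\Gamma$, because $\Gamma\to SL_2(\mathbb F_q)$ splits.

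In the remaining cases $p-1=na$ for an integer $a$. Then $P'=P$, $\Phi'=\Phi$ and $c=a(n-1)=(p-1)m$.

We may take $\lambda_1=\omega_1$. The weights in $\omega_1+Q$ of norm at most $m$ form the orbit $\mathcal W\omega_1$. So $\Delta(\omega_1)$ and $\nabla(\omega_1)$ are both the natural representation. Let $V$ be its dual. Then $V\in\mathcal D(0)$.

*Step 1: $H^c(\mathfrak L,V)\ne0$.* Consider the subalgebra
$$\mathfrak p=\{x\in\mathfrak{sl}_n(k[[t]]):x_{1j}\equiv0\bmod t^a\text{ for all }j\ge2\}.$$
The quotient $\mathfrak L/\mathfrak p$ is the space of row vectors $w\in(k[t]/t^a)^{n-1}$, of dimension $c$. An element $x\in\mathfrak p$ with lower right block $x'$ acts on it by $w\mapsto x_{11}w-wx'$. The trace of this map is
$$a\big((n-1)x_{11}(0)-\operatorname{tr}x'(0)\big)=(p-1)x_{11}(0).$$
On the first coordinate functional $v\in V$, the element $x$ acts by $-x_{11}(0)$.

Let $\xi$ span $\bigwedge^c(\mathfrak L/\mathfrak p)^*$, and put $\eta=\xi\otimes v$. For $x\in\mathfrak p$ we have $\iota_x\eta=0$ and $x\cdot\eta=-p\,x_{11}(0)\eta=0$. Cartan's formula gives $\iota_xd\eta=0$. So $d\eta$ is an alternating $(c+1)$-form on the $c$-dimensional space $\mathfrak L/\mathfrak p$, and therefore $d\eta=0$.

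The weight of $\eta$ is $-p\omega_1$, of norm $pm=c+m$. Cochains of degree $c-1$ have weights of norm at most $c-1+m$. Hence $\eta$ is not a coboundary.

*Step 2: $V$ embeds in $\mathcal H^c(\Phi V)$.* By Proposition 5.3, $\Phi V\in\mathcal D(c)$. Lemma 5.1 then gives
$$\mathcal H^c(\Phi V)^{(1)}=H^c(\mathfrak L,V)\ne0.$$
A weight $\nu$ of $\mathcal H^c(\Phi V)$ has $\delta(\nu)=0$, so $|\nu|\le m$. It also satisfies $\nu\equiv p\nu\equiv-\omega_1\pmod Q$. Thus $\nu\in-\mathcal W\omega_1$, and every simple submodule is isomorphic to $V$.

*Step 3: $V$ embeds in $\mathcal H^{bc}(\Phi^bV)$ for all $b\ge1$.* Suppose this holds for $b$. Since $\Phi^bV\in\mathcal D(bc)$, the embedding defines a morphism $V[-bc]\to\Phi^bV$. Its cone $C$ has no $\mathbf G$-cohomology, and the cohomology modules of $C$ are quotients of those of $\Phi^bV$. So $C\in\mathcal D(bc)$.

By Proposition 5.3, $\Phi C$ has no cohomology modules below degree $(b+1)c$. Hence $\mathcal H^c(\Phi V)\to\mathcal H^{(b+1)c}(\Phi^{b+1}V)$ is injective. Step 2 completes the induction.

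*Step 4.* By (5.1) and Step 3,
$$H^{rc}(\mathbf G,B_{\omega_1})=\operatorname{Hom}_{\mathbf G}\big(V,\mathcal H^{rc}(\Phi^rV)\big)\ne0.$$
The module $B_{\omega_1}$ is the first step of the filtration of $\mathcal O^{\rm tw}/k$. By (6.1), the quotient has no cohomology in degree $rc-1$. So this nonzero group injects into $H^{rc}(\mathbf G,\mathcal O^{\rm tw}/k)$. Apply (6.2). ∎

## 7. Finiteness

Fix a finite-dimensional $\mathbf G$-module $M$ whose weights have norm at most $\rho$. We first show that only finitely many layers $\mathcal T_s$ contribute in each degree. We then show that each layer contributes a finite-dimensional space.

**Lemma 7.1.** If $|\lambda|>\rho+2i$, then $H^i(\mathbf G,M\otimes B_\lambda)=0$.

*Proof.* Suppose that $X$ is concentrated in degrees $\ge0$, and that for all $j$ the weights of $\mathcal H^j(X)$ have norm at most $R+j$. Lemma 5.2 and induction on $j$ show that the weights of $\mathcal H^j(\Phi X)$ have norm at most $R/p+j$.

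Consequently the weights of $\mathcal H^j(\Phi^r(M\otimes\Delta(\lambda)^*))$ have norm at most $(\rho+|\lambda|)/q+j$. For $j\le i$ this is less than $|\lambda|$. Apply (5.1) and Corollary 4.2(3), as in the proof of Theorem A. ∎

### Supports

We now use bounded modules that need not be rational. Frobenius twists still make sense for them. The map $\mathcal O_s\to\mathcal O$, $f\mapsto f\circ F^r$, dualizes to an algebra homomorphism $U\to S_s$. This homomorphism sends $\Lambda_\alpha(u)$ to $\Lambda_\alpha(u^q)$. Pulling back an $S_s$-module $Y$ along it gives a bounded module $Y^{(r)}$.

Let $Z\subset k^\times$. Say that a finite-dimensional bounded module is *supported on $Z$* if the following holds. For every joint eigenvalue $\chi$ of the commuting operators $\Lambda_{\alpha,j}$, each series $\chi(\Lambda_\alpha(u))$ is a product of integer powers of polynomials $1-zu$ with $z\in Z$.

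This property passes to subquotients and extensions. It passes to tensor products and duals because $\Lambda_\alpha(u)$ is group-like. Finite-dimensional $\mathbf G$-modules are supported on the empty set. If $Y$ is supported on $Z$, then $Y^{(r)}$ is supported on $Z^{1/q}$, since $1-zu^q=(1-z^{1/q}u)^q$.

A point $y$ of $\operatorname{Spec}A_\lambda$ is the same as a family of dominant weights $(\mu_z)_{z\in k}$ with sum $\lambda$. The correspondence is
$$y(\Lambda_\alpha(u))=\prod_z(1-zu)^{\mu_z(h_\alpha)}.$$
Put $Z(y)=\{z\ne0:\mu_z\ne0\}$.

**Lemma 7.2.** The modules $\Delta(\lambda,y)$ and $\nabla(\lambda,y)$ are supported on $Z(y)$.

*Proof.* We prove a tensor factorization of the kind due to Chari and Pressley (compare [BMM, Theorem 1.5.2]). The substitution $t\mapsto t+z$ preserves $U_{\mathbb Z}[z]$. It therefore gives a Hopf automorphism $\tau_z$ of $U$ for each $z\in k$. Put
$$Y=\bigotimes_{\mu_z\ne0}\tau_z^*\Delta(\mu_z).$$
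The composition factors of $\tau_z^*\Delta(\mu_z)$ are simple $G$-modules on which $U$ acts by evaluation at $t=z$. On their $\nu$-weight spaces, $\Lambda_\alpha(u)$ acts by $(1-zu)^{\nu(h_\alpha)}$. Thus $Y$ is supported on $Z(y)$.

The weights of $Y$ are $\le\lambda$, so $Y$ is an $S_s$-module, where $\lambda=\lambda_s$. The tensor product $v$ of the generators has weight $\lambda$, and $A_\lambda$ acts on it through $y$.

We claim that $v$ generates $Y$. Choose $l$ so that every $\Delta(\mu_z)$ is a $J_l$-module. Given $z$ and $a$, choose $f\in k[t]$ with $f\equiv(t-z)^a$ modulo $(t-z)^l$, and $f\equiv0$ modulo $(t-z')^l$ for the other points $z'$ that occur. Then $(x_\alpha f)^{(j)}$ acts on $Y$ as the operator $(x_\alpha t^a)^{(j)}$ on $\Delta(\mu_z)$, tensored with the identity on the other factors. These divided powers generate $U$, so the claim follows.

Hence $\Delta(\lambda,y)$ surjects onto $Y$. By (I2) the two have equal dimension, so they are isomorphic. Finally, transposition fixes $U^0$, so $\nabla(\lambda,y)$ has the same joint eigenvalues. ∎

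**Lemma 7.3.** If $Y$ is supported on $Z$ and $Z(y)\not\subset Z$, then $\operatorname{Ext}^*(\Delta(\lambda,y),Y)=0$.

*Proof.* Induct on the least $a$ such that $Y$ is an $S_a$-module; the case $a=-1$ is $Y=0$. We may assume that $Y$ is simple and $e_\mu Y\ne0$, where $\mu=\lambda_a$.

Choose a one-dimensional quotient $k_{y'}$ of the $A_\mu$-module $e_\mu Y$. Then $Z(y')\subset Z$, so $(\mu,y')\ne(\lambda,y)$. By (4.1) there is a nonzero map $Y\to\nabla(\mu,y')$, and it is injective.

Its cokernel is killed by $e_\mu$, because $e_\mu\nabla(\mu,y')$ has dimension one. By Lemma 7.2 the cokernel is supported on $Z$. The induction hypothesis applies to the cokernel, and Proposition 4.1(5) applies to $\nabla(\mu,y')$. The long exact sequence finishes the proof. ∎

**Proposition 7.4.** The space $H^i(\mathbf G,M\otimes\mathcal T_s)$ is finite-dimensional for all $i$ and $s$.

*Proof.* Use the notation of Proposition 3.1. Put
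$$X=M^*\otimes(Se\otimes_AeS).$$
Here $U$ acts diagonally: in the usual way on $M^*$ and $Se$, and through the antipode and $F^r$ on the right module $eS$. Then $X$ is a bounded module with a commuting action of $A$, and it is free of finite rank over $A$. By the proof of Corollary 3.2,
$$M\otimes\mathcal T_s=\varinjlim_j(X/A_+^jX)^*.\tag{7.1}$$

Choose $s'$ so that $X$ is an $S_{s'}$-module. By Proposition 4.1(2) and transposition, the trivial right $S_{s'}$-module has a finite resolution $R_\bullet$ by finitely generated projectives. Then
$$C=R_\bullet\otimes_{S_{s'}}X$$
is a bounded complex of finitely generated projective $A$-modules. For every ideal $\mathfrak a\subset A$,
$$H_i(C/\mathfrak aC)^*=\operatorname{Tor}_i^{S_{s'}}(k,X/\mathfrak aX)^*=\operatorname{Ext}^i(X/\mathfrak aX,k).\tag{7.2}$$

Tensoring with a finite-dimensional bounded module and with its dual are exact adjoint functors on bounded modules. They are therefore adjoint on Ext groups. For a point $y$ of $\operatorname{Spec}A$, (7.2) becomes
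$$H_i(C\otimes_Ak_y)^*=\operatorname{Ext}^i\big(\Delta(\lambda,y),\,M\otimes\nabla(\lambda,y)^{(r)}\big).$$
The second argument is supported on $Z(y)^{1/q}$. By Lemma 7.3, these groups all vanish unless $z\mapsto z^q$ maps $Z(y)$ into itself.

The set $Z(y)$ has at most $d=\sum_{\alpha\text{ simple}}\lambda(h_\alpha)$ elements. If it is stable under $z\mapsto z^q$, it lies in $\mathbb F_{q^{d!}}$. Only finitely many points $y$ have this property.

At every other point $C\otimes_Ak_y$ is exact, so the localization of $C$ at $y$ is exact by Nakayama's lemma. Thus each finitely generated module $H_i(C)$ has finite support, and is finite-dimensional over $k$.

By (7.1), (7.2) and Proposition 4.1(3),
$$H^i(\mathbf G,M\otimes\mathcal T_s)^*=\varprojlim_jH_i(C/A_+^jC)=H_i(C)\otimes_A\hat A,$$
where $\hat A$ is the $A_+$-adic completion. The second equality uses the Mittag-Leffler condition for finite-dimensional spaces and the flatness of $\hat A$. The right side is finite-dimensional. ∎

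### Proof of Theorem C

Fix $i$. By Lemma 7.1 and Corollary 3.2, $H^i(\mathbf G,M\otimes(\mathcal O/\mathcal O_s)^{\rm tw})=0$ for large $s$. By Lemma 2.2, $H^i(\Gamma,M)$ is then a quotient of $H^i(\mathbf G,M\otimes\mathcal O_s^{\rm tw})$. This space is finite-dimensional by Proposition 7.4.

The kernel of $\Gamma\to G(\mathbb F_q)$ is pro-$p$, so it acts trivially on every simple discrete $k\Gamma$-module. By Steinberg's restriction theorem, every such module is the restriction of a simple $G$-module. By induction on length, $H^i(\Gamma,N)$ is finite-dimensional for every finite-dimensional discrete $k\Gamma$-module $N$. Shapiro's lemma now shows that $H^i(\Gamma'',\mathbb F_p)$ is finite for every open subgroup $\Gamma''\subset\Gamma$.

Finally, let $\Gamma'$ and a finite module be as in the theorem. Choose an open normal pro-$p$ subgroup $\Gamma''$ of $\Gamma'$ that lies in $\Gamma$ and acts trivially on the module. Its cohomology with these coefficients is finite in each degree, by induction on the order of the module. The Hochschild–Serre spectral sequence gives the result for $\Gamma'$.

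For a pro-$p$ group, finiteness of all $H^i(-,\mathbb F_p)$ is equivalent to type $FP_\infty$. ∎

## 8. Number fields

Here $H^*_{\rm cts}(G(K[[t]]),-)$ means $\varinjlim_l H^*(G(K[t]/t^l),-)$, as in [Kn].

**Proposition 8.1.** For a number field $K$, inflation is an isomorphism in all degrees:
$$H^*(G(K),K)\xrightarrow{\ \sim\ }H^*_{\rm cts}(G(K[[t]]),K).$$

*Proof.* The additive group $K$ is a direct summand of $\mathbb C$, so it suffices to use coefficients in $\mathbb C$. We use three known results.

1. For a unipotent group $N$ over $\mathbb Q$, there is a natural isomorphism $H^*(N(\mathbb Q),\mathbb C)\cong H^*(\operatorname{Lie}N\otimes\mathbb C)$ [Pi].
2. For $b>0$, the continuous cohomology $H^b(t\mathfrak g_{\mathbb C}[[t]])$ is finite-dimensional and has no nonzero $\mathfrak g_{\mathbb C}$-invariants [GL].
3. Let $E$ be a nontrivial irreducible algebraic representation of $G(K\otimes_{\mathbb Q}\mathbb C)$, and fix $i$. If $\mathfrak o_\Sigma$ denotes the ring of $\Sigma$-integers, then $H^i(G(\mathfrak o_\Sigma),E)=0$ for every sufficiently large finite set $\Sigma$ of primes. Indeed, by [BFG], only constant automorphic forms contribute below the sum of the local ranks at $\Sigma$. Their contribution vanishes by Wigner's lemma.

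Homology commutes with increasing unions. So (3) and duality give $H^*(G(K),E)=0$ for every such $E$.

Let $N_l=\ker(G(K[t]/t^l)\to G(K))$. By (1),
$$\varinjlim_lH^*(N_l,\mathbb C)\cong\bigotimes_{K\hookrightarrow\mathbb C}H^*(t\mathfrak g_{\mathbb C}[[t]]).$$
By (2), each positive degree is a finite direct sum of representations $E$ as in (3). The colimit of the Hochschild–Serre spectral sequences is therefore concentrated in its bottom row. ∎

The real cohomology of $G(K)$ was computed by Borel and Yang [BY], so this determines $H^*_{\rm cts}(G(K[[t]]),K)$ in every degree.
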